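\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=27truemm]{geometry}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\nc}{\newcommand}
\nc{\C}{\mathbb{C}} \nc{\Z}{\mathbb{Z}} \nc{\F}{\mathbb{F}} \nc{\K}{\mathbb{K}}
\nc{\g}{\mathfrak{g}} \nc{\h}{\mathfrak{h}} \nc{\frk}{\mathfrak{k}}
\nc{\frt}{\mathfrak{t}} \nc{\frn}{\mathfrak{n}} \nc{\fra}{\mathfrak{a}}
\nc{\frsl}{\mathfrak{sl}} \nc{\frso}{\mathfrak{so}} \nc{\frgl}{\mathfrak{gl}}
\nc{\U}{\mathbf{U}} \nc{\Ui}{\mathbf{U}^{\imath}} \nc{\hU}{\widehat{\mathbf{U}}^{\imath}}
\nc{\bN}{\mathbf{N}} \nc{\bM}{\mathbf{M}} \nc{\bG}{\mathbf{G}}
\nc{\cU}{\mathcal{U}} \nc{\cP}{\mathcal{P}} \nc{\cR}{\mathcal{R}} \nc{\cI}{\mathcal{I}}
\nc{\cX}{\mathcal{X}} \nc{\cY}{\mathcal{Y}} \nc{\cW}{\mathcal{W}} \nc{\cO}{\mathcal{O}}
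\nc{\inv}{^{-1}} \nc{\ol}{\overline} \nc{\lm}{\lambda} \nc{\ep}{\varepsilon}
\nc{\la}{\langle} \nc{\ra}{\rangle} \nc{\hh}{[[\hbar]]}
\nc{\rad}{\triangleleft} \nc{\tp}{\mathrm{top}}
\nc{\tr}{\operatorname{tr}} \nc{\Ad}{\operatorname{Ad}} \nc{\End}{\operatorname{End}}

\title[Highest weight theory for $\imath$quantum groups]{Triangular decomposition and Kazhdan--Lusztig characters for $\imath$quantum groups of all finite types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a highest weight theory for every $\imath$quantum group of finite type. We prove Watanabe's conjecture on triangular decompositions, with an enlarged set of marked vertices in types CI and FI, and we determine the algebra acting on highest weight vectors. We then show that the resulting category $\cO$ of classical weight modules is equivalent to the corresponding category for the fixed point Lie algebra. In particular, the characters of its irreducible objects are given by Kazhdan--Lusztig polynomials.
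\end{abstract}

\maketitle

\section{Introduction}
The representation theory of a complex simple Lie algebra $\g$ rests on its triangular decomposition. This decomposition gives the Verma modules and the category $\cO$, whose irreducible characters are given by the Kazhdan--Lusztig formula. The quantum group $\U=U_q(\g)$ inherits a triangular decomposition from its presentation, and it has a parallel theory.

Let $\frk$ be the fixed point subalgebra of an involution of $\g$. Letzter \cite{Le99} deformed $U(\frk)$ to a coideal subalgebra $\Ui\subset\U$, now called an $\imath$quantum group. Since $\frk$ is reductive, one expects a highest weight theory for $\Ui$ too. However, the generators of $\Ui$ are adapted to $\g$ and not to $\frk$. Letzter \cite{Le19} found commutative subalgebras deforming a Cartan subalgebra of $\frk$, but they do not come with a root decomposition.

For this reason, Verma modules have been constructed for one family at a time. Molev \cite{M06} treated $(\frsl_{2n},\mathfrak{sp}_{2n})$, Watanabe \cite{Wa17} one quasi-split family of type AIII, Wenzl \cite{We20} the pair $(\frsl_n,\frso_n)$, and Kolb and Stephens \cite{KS24} the pair $(\frso_{2n},\frso_{2n-1})$. Most recently, Stroppel and Wang \cite{SW26} studied $(\frgl_4,\frgl_2\times\frgl_2)$ in detail, including BGG resolutions, and Wang \cite{W26} gave a common construction for both quasi-split families of type AIII. These works aim mainly at finite-dimensional modules. To our knowledge, no triangular decomposition was known for an exceptional pair, and no Kazhdan--Lusztig formula was known for any of the families above.

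A framework for all types was proposed by Watanabe \cite{Wa21}. He marked certain vertices $j$ of the Satake diagram. They determine a toral subalgebra $\frt'\subset\frk$, usually smaller than a Cartan subalgebra. He wrote the corresponding generators as $B_j=(l_j-l_j\inv)/(q_j-q_j\inv)$, and enlarged $\Ui$ to an algebra $\cU$ which contains the $l_j$ and acts on all \emph{classical weight modules}. He conjectured that $\cU$ has a triangular decomposition deforming one of $\frk$, with a middle factor that is commutative on highest weight vectors \cite[Conjecture 3.3.3]{Wa21}. He verified this for four families with $\g=\frsl_n$.

In this paper, we prove the conjecture by a uniform argument and determine the resulting highest weight theory. There are three main results.

First, $\cU$ has a Poincar\'e--Birkhoff--Witt (PBW) basis adapted to a triangular decomposition $\frk=\frn^-\oplus\frt\oplus\frn$, and the algebra $C$ acting on highest weight vectors is commutative (Theorems \ref{PBW} and \ref{conj}). No denominators beyond those of \cite{Wa21} are needed. Hence every character of $C$ defines a Verma module of the classical size.

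Second, we compute $C$ as an algebra of functions of $\lm\in\frt^*$ (Theorem \ref{coord}). We have $\frt=\frt'\oplus\bigoplus_{\gamma}\C z_\gamma$, where $\gamma$ runs over a set of orthogonal roots of $\g$. Each direction $z_\gamma$ contributes one polynomial generator to $C$, namely a quantum number $[\lm(z_\gamma)+s_\gamma]_{q_\gamma}$ with a constant $s_\gamma$.

Third, the category $\cO^\imath$ of classical weight modules built from highest weight modules is equivalent to its counterpart for $\frk$ (Theorem \ref{equiv}). Consequently, the irreducible modules $L^\imath$ and the Verma modules $M^\imath$ satisfy
$$
[L^\imath(w\cdot\lm)]=\sum_{y\leq w}(-1)^{\ell(w)-\ell(y)}P_{y,w}(1)\,[M^\imath(y\cdot\lm)].
$$
This covers all highest weights that specialize at $q=1$, including singular and nonintegral ones (Corollary \ref{KL}).

The main step is the first one. We filter $\Ui$ by giving degree zero to the marked and black vertices. The associated graded algebra is a smash product with a quantized nilradical $\bN$. Passing to eigenvectors of the $B_j$ replaces the product of $\bN$ by a twisted product, and the twist is triangular. We order the roots of $\bN$ by slope, and show by a convexity argument that the PBW basis survives the twist. The comparison of $\Ui$ with $\U^-$ through leading terms is due to Letzter and Kolb (see \cite{Ko14}), and it is also the starting point of \cite{W26}. The twist is a form of the vertex-IRF transformation for $\frsl_2$ \cite{B91,R00,St03}. The other results combine the PBW basis with the formal rigidity of $U(\frk)$. The rigidity argument goes back to Drinfeld \cite{D90}, and was applied to quantum symmetric pairs in \cite{DNTY23}.

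Let us state the limits of these results. The parameter $q$ is an indeterminate. For highest weights that do not specialize at $q=1$, we construct the Verma modules but do not compute the irreducible characters. In types CI (of rank at least $3$) and FI, the subalgebra $\frt'$ of \cite{Wa21} contains no regular element of $\frk$. In these two types we mark more vertices, and we prove the conjecture for the larger marking only.

Section 2 fixes the notation and describes the associated graded algebra of $\Ui$. Section 3 constructs the PBW basis. In Section 4 we complete the proof of the conjecture and compute $C$. Section 5 treats the category $\cO^\imath$. The markings are listed at the end.

\section{$\imath$quantum groups}
\subsection{Quantum symmetric pairs}
We use the conventions of \cite{Wa21}. Let $\g$ be a complex simple Lie algebra, with Cartan subalgebra $\h$, positive roots $\Phi^+$, simple roots $\alpha_i$, and Chevalley generators $e_i,f_i,h_i$ $(i\in I)$. Let $(I,I_\bullet,\tau)$ be a Satake diagram, $I_\circ=I\setminus I_\bullet$, $\theta$ the associated involution, and $\frk=\g^\theta$. The involution acts on roots by $-w_\bullet\tau$, and it is the identity on the subalgebra $\g_\bullet$ attached to $I_\bullet$. The center of $\frk$ has dimension at most one.

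Put $q=e^\hbar$, $q_\beta=q^{(\beta,\beta)/2}$ and $q_i=q_{\alpha_i}=q^{d_i}$. Let $A$ be either $\C\hh$ or its subring $\K_1$ of elements algebraic over $\C(q)$. It is a discrete valuation ring with uniformizer $q-1$. We write $\F$ for its fraction field, a subscript $\F$ for extension of scalars, and a bar for reduction modulo $q-1$. In \cite{Wa21}, one has $A=\K_1$ and the ground field is the algebraic closure of $\F$. Enlarging the field changes nothing in Sections 2, 3, \ref{rigidity} and \ref{Verma}. Set
$$
[z;n]_p=\frac{p^nz-p^{-n}z\inv}{p-p\inv},\qquad \{z;n\}_p=p^nz+p^{-n}z\inv,\qquad (z;0)_p=\frac{z-1}{p-1},
$$
and $[n]_p=[1;n]_p$. We omit $p$ when it is clear.

Let $\U$ be the $A$-subalgebra of the quantum group generated by $E_i,F_i,K_i^{\pm1},(K_i;0)_{q_i}$, so that $\ol{\U}=U(\g)$. The coproduct is
$$
\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\quad \Delta(F_i)=F_i\otimes K_i\inv+1\otimes F_i,\quad \Delta(K_i)=K_i\otimes K_i,
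$$
and $T_i$ is Lusztig's automorphism $T''_{i,1}$. A \emph{finite} $\U$-module is a type $1$ weight module which is free of finite rank over $A$.

For $i\in I_\bullet$ put $B_i=F_i$ and $k_i=K_i$. For $i\in I_\circ$ put
$$
B_i=F_i+\varsigma_iT_{w_\bullet}(E_{\tau(i)})K_i\inv,\qquad k_i=K_iK_{\tau(i)}\inv,
$$
with parameters $\varsigma_i\in A^\times$ as in \cite[Sections 2.1, 2.2]{Wa21}. The elements $B_i,k_i^{\pm1}$ $(i\in I)$ and $E_i$ $(i\in I_\bullet)$ generate a right coideal subalgebra $\Ui_\F\subset\U_\F$. Set $\Ui=\Ui_\F\cap\U$. We use two known facts.
\begin{itemize}
\item[(F1)] $\ol{\Ui}=U(\frk)$ (\cite[Theorem 4.8]{Le99}, \cite[Section 2.4]{Wa21}).
\item[(F2)] If a set of monomials $F_{\mathbf i}=F_{i_1}\cdots F_{i_r}$ is a basis of $\U^-_\F$, then the monomials $B_{\mathbf i}=B_{i_1}\cdots B_{i_r}$ form a basis of $\Ui_\F$ as a left module over the algebra generated by the $k_i^{\pm1}$ and the $E_i$, $i\in I_\bullet$ \cite[Proposition 6.2]{Ko14}.
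\end{itemize}

\subsection{Markings and classical weight modules}
For $I_\otimes\subset I_\circ$, put $b_j=\ol{B_j}$ and
$$
\h'=\h^\theta+\sum_{j\in I_\otimes}\C h_j,\qquad \frt'=\h^\theta+\sum_{j\in I_\otimes}\C b_j,\qquad \Gamma=\{\gamma\in\Phi^+\mid \gamma|_{\h'}=0\}.
$$

\begin{defi}\label{marking}
We call $I_\otimes$ a \emph{regular marking} if the following hold.
\begin{itemize}
\item[(M1)] Each $j\in I_\otimes$ is fixed by $\tau$ and is adjacent to no vertex of $I_\otimes\cup I_\bullet$.
\item[(M2)] The roots in $\Gamma$ are mutually orthogonal.
\item[(M3)] $\frt'+[\frk,\frk]=\frk$.
\end{itemize}
\end{defi}

Every Satake diagram has a regular marking. Outside types CI and FI, the marking of \cite{Wa21} is regular; see the list at the end of the paper. We fix a regular marking. As in \cite[Section 3.2]{Wa21}, we take $\varsigma_j=q_j\inv$ for $j\in I_\otimes$, which does not change the isomorphism class of $\Ui_\F$. Then
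$$
B_j=F_j+q_j\inv E_jK_j\inv,\qquad \Delta(B_j)=B_j\otimes K_j\inv+1\otimes B_j\qquad(j\in I_\otimes).
$$
We identify $\h'$ with $\frt'$ by the identity on $\h^\theta$ and $h_j\mapsto b_j$. In this way, weights of $\g$ restrict to $\frt'$.

A \emph{classical weight module} is a $\Ui_\F$-module on which the commuting elements $(k_i;0)$, $i\in I$, and $B_j$, $j\in I_\otimes$, are diagonalizable with eigenvalues in $A$. Finite $\U$-modules give examples \cite[Section 3.1]{Wa21}. On such a module, let $l_j$ be the operator which has the same eigenspaces as $B_j$, has eigenvalues in $1+(q-1)A$, and satisfies $B_j=[l_j;0]_{q_j}$. Consider the commutative rings
$$
\cP=A\bigl[l_j^{\pm1},(l_j;0),\{l_j;n\}\inv\mid j\in I_\otimes,\ n\in\Z\bigr],\qquad \cR=\cP\otimes\U^\theta,
$$
where $\U^\theta=A[k_i^{\pm1},(k_i;0)\mid i\in I]$. They are localizations of polynomial rings over $A$, and $\ol{\cR}=S(\frt')$. An integral weight $\mu$ defines an automorphism $\sigma^\mu$ of $\cR$. It multiplies $l_j$ by $q_j^{\mu(h_j)}$, and it multiplies $k_i$ by the eigenvalue of $k_i$ in weight $\mu$.

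Let $\cU$ be the $A$-algebra of natural operators on classical weight modules generated by $\Ui$ and $\cP$. For $A=\K_1$, it is the algebra $\cU^\imath_{\K_1}$ of \cite{Wa21}. Its weight spaces are
$$
\cU_\mu=\{u\in\cU\mid ru=u\,\sigma^\mu(r)\text{ for all }r\in\cR\}.
$$
They depend only on $\mu|_{\frt'}$.

The $(q-1)$-adic completion $\hU$ of $\Ui$ acts faithfully on the sum of the completions of the finite $\U$-modules. On these modules $l_j$ acts as the element
$$
\tfrac12\Bigl((q_j-q_j\inv)B_j+\sqrt{(q_j-q_j\inv)^2B_j^2+4}\Bigr)\in1+\hbar\hU.
$$
We therefore have a homomorphism $\cU\to\hU$, and by (F1) a reduction map $\cU\to U(\frk)$, $u\mapsto\ol u$. It sends $(l_j;0)$ to $b_j$.

\subsection{The quantized nilradical}
Put $J=I_\bullet\cup I_\otimes$ and $\Psi=\Phi^+\setminus\Phi_J$, where $\Phi_J$ is the root subsystem attached to $J$. For $\beta=\sum c_i\alpha_i$, put $\deg\beta=\sum_{i\notin J}c_i$. We grade $\U$ and $U(\g)$ by giving degree $\deg\beta$ to the elements of weight $-\beta$.

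Fix $\xi\in\h'$, real on all roots, such that $\alpha_j(\xi)>0$ for $j\in J$, and such that the only positive roots vanishing on $\xi$ are those in $\Gamma$. The \emph{slope} of $\beta\in\Psi$ is $\beta(\xi)/\deg\beta$.

Order $\Phi^+$ by decreasing values of $\beta(\xi')/(\deg\beta+\epsilon\operatorname{ht}\beta)$, where $\epsilon>0$ is small and $\xi'$ is a generic real element of $\h$ close to $\xi$. This is a convex order. It begins with $\Phi_J^+$ and continues with $\Psi$ in weakly decreasing order of slope. By \cite{P94}, it comes from a reduced expression $s_{i_1}s_{i_2}\cdots$ of the longest element. Let $F_\beta=T_{i_1}\cdots T_{i_{k-1}}(F_{i_k})$ be the corresponding root vectors. Their ordered monomials form an $A$-basis of $\U^-$. By the Levendorskii--Soibelman relations, the monomials supported on an interval span a subalgebra \cite[Theorem 9.3]{DP93}.

Let $\bN$ be the subalgebra attached to the interval $\Psi$. Write $\bN_\beta$ for its part of weight $-\beta$, and $\bN_d$ for its part of degree $d$. Let $\U_J$ be the Levi subalgebra of $\U$ attached to $J$. We use the right adjoint action $y\rad u=S(u_{(1)})yu_{(2)}$, which satisfies
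\begin{equation}\label{smash}
yu=u_{(1)}(y\rad u_{(2)}).
\end{equation}
The next lemma is well known. We recall the argument in our conventions.

\begin{lem}\label{nil}
The algebra $\bN$ is stable under $\rad\,\U_J$. It is generated by $\bN_1$, and $\bN_1=\sum_{i\notin J}F_i\rad\U_J^-$.
\end{lem}

\begin{proof}
We first work over $\F$. For $y\in\U^-$ and $j\in J$, the element $y\rad E_j=-K_j\inv[E_j,y]$ lies in $\U^-$ exactly when one of Lusztig's skew derivations kills $y$. This is equivalent to $y\in T_j(\U^-)$ \cite[3.1.6, 38.1.6]{Lu10}. So $\bN$ lies in the joint kernel of these derivations for $j\in J$. It equals the joint kernel, because $\U^-=\U_J^-\otimes\bN$ and the joint kernel in $\U_J^-$ consists of the scalars.

The $F_i\rad\U_J^-$ with $i\notin J$ generate a $\U_J$-stable subalgebra $\bN'\subset\U^-$, and $\U^-=\U_J^-\bN'$. Hence $\bN'\subset\bN$, and equality follows by comparing dimensions. The statements over $A$ follow from their classical versions by Nakayama's lemma.
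\end{proof}

\subsection{Leading terms}
Let $\U^{\imath,d}$ be the set of elements of $\Ui$ whose homogeneous components have degree at most $d$. Taking the component of degree $d$ identifies $\U^{\imath,d}/\U^{\imath,d-1}$ with a submodule $\bG_d\subset\U$, and $\bG=\bigoplus\bG_d$ is a subalgebra. For $i\notin J$, the leading term of $B_i$ is $F_i$. The subalgebra
$$
\bM=A[B_j\mid j\in I_\otimes]\;\U_\bullet^-\,\U^\theta\,\U_\bullet^+\subset\Ui
$$
lies in degree zero.

\begin{prop}\label{gr}
Multiplication gives an isomorphism
$$
A[B_j\mid j\in I_\otimes]\otimes\U_\bullet^-\otimes\U^\theta\otimes\U_\bullet^+\otimes\bN\longrightarrow\bG .
$$
The algebra $\bG$ is generated by $\bM$ and the $F_i$, $i\notin J$. Every element of $U(\frk)$ of degree at most $d$ is the reduction of an element of $\U^{\imath,d}$.
\end{prop}

\begin{proof}
Put $\bG'=\bM\bN$. By the classical PBW theorem, the reduction of the tensor product injects into $U(\g)$. Hence the multiplication map is injective, and $\bG'_\F\cap\U=\bG'$.

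By \eqref{smash}, $\bG'$ is a subalgebra. In particular,
\begin{equation}\label{rightB}
yB_j=B_j(y\rad K_j\inv)+y\rad B_j\qquad(j\in I_\otimes).
\end{equation}
For a weight vector $y\in\bN_1$, this expresses $y\rad F_j$ through $B_j$, $y$ and $y\rad E_j$. For $j\in I_\bullet$, the element $y\rad F_j$ is a $q$-commutator of $y$ and $F_j$. By Lemma \ref{nil} and induction on the height, $\bG'$ is generated by $\bM$ and the $F_i$, $i\notin J$. Thus $\bG'\subset\bG$.

Choose monomials $F_{\mathbf i}$ forming a basis of the free left $\U^-_{J,\F}$-module $\U^-_\F$. By (F2), we have $\Ui_\F=\sum\bM_\F B_{\mathbf i}$. The leading terms $F'_{\mathbf i}$ of the $B_{\mathbf i}$ lie in $\bG'$. They are left linearly independent over $\bM_\F$. Indeed, for the grading which counts all white vertices, the leading term of $F'_{\mathbf i}$ is $F_{\mathbf i}$, and the $F_{\mathbf i}$ are left independent over $\U_{J,\F}$. So every leading term of an element of $\Ui$ lies in $\bG'_\F\cap\U=\bG'$.

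For the last assertion, take a lift of minimal degree. If its degree exceeded $d$, its leading term would lie in $\bG\cap(q-1)\U=(q-1)\bG$, and we could lower the degree.
\end{proof}

\section{Triangular decomposition}
\subsection{Rank one}
In this subsection $\g=\frsl_2$. The ring $\cP$ has a single variable $l$, and $\sigma(l)=ql$. Put $E'=q\inv EK\inv$ and $B=F+E'$. For a finite module $V$, let $V_n$ be the weight space on which $K=q^n$. Consider the $\cP$-linear operator
$$
B^l=[l;0]K\inv+B\qquad\text{on }\cP\otimes V.
$$
Its eigenvalues were found by Koornwinder \cite{K93}. The following lemma is a version of the vertex-IRF transformation \cite{B91,R00,St03}. We give a proof because we need to control the denominators. The vectors $f_\ep$ below are modeled on the fusion operators of \cite{EV99}.

\begin{lem}\label{IRF}
There are $\cP$-linear automorphisms $\psi$ of $\cP\otimes V$, natural in the finite module $V$, with the following properties.
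\begin{enumerate}
\item If $v\in V_n$, then $B^l\psi(v)=[l;n]\psi(v)$.
\item If $v\in V_n$ and $w\in W_m$, then there are $w_k\in\cP\otimes W_{m-2k}$ such that
$$
\psi(v)\otimes\sigma^n(\psi(w))=\psi\Bigl(v\otimes w+\sum_{k>0}E'^kv\otimes w_k\Bigr).
$$
\item Modulo $q-1$, the map $\psi$ is the action of a fixed element $g\in SL_2(\C)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathbb V$ be the vector representation, with $Kv_\pm=q^{\pm1}v_\pm$, $Fv_+=v_-$ and $E'v_-=v_+$. Put
$$
p_+=\frac{v_++lv_-}{\{l;1\}},\qquad p_-=l\inv v_--v_+,\qquad \kappa_n=\frac{(q-q\inv)q^{n+1}l}{\{l;n+1\}}.
$$
Then $B^lp_\pm=[l;\pm1]p_\pm$. These two vectors form a basis, with determinant $\{l;0\}/\{l;1\}$. For a sequence $\ep$ of signs with sum $n$, define recursively, starting from $p_\emptyset=f_\emptyset=1$,
$$
p_{\ep\pm}=p_\ep\otimes\sigma^n(p_\pm),\qquad f_{\ep-}=f_\ep\otimes v_-,\qquad f_{\ep+}=f_\ep\otimes v_++\kappa_nE'f_\ep\otimes v_-.
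$$
Both families are bases of $\cP\otimes\mathbb V^{\otimes r}$. The vector $f_\ep$ has weight $n$. On a tensor product, $B^l$ acts as $B^l\otimes K\inv+1\otimes B$, so $B^lp_\ep=[l;n]p_\ep$. Define $\psi(f_\ep)=p_\ep$. Then (1) holds.

We check naturality. The homomorphisms between tensor powers of $\mathbb V$ are generated by insertions of the invariant $c=v_+\otimes v_--qv_-\otimes v_+$ and contractions with the invariant form
$$
\mathrm{ev}(v_+\otimes v_-)=1,\qquad \mathrm{ev}(v_-\otimes v_+)=-q,\qquad \mathrm{ev}(v_\pm\otimes v_\pm)=0.
$$
We claim that both $z=p$ and $z=f$ satisfy
\begin{equation}\label{TL}
\begin{gathered}
\mathrm{ev}(z_{\ep++})=\mathrm{ev}(z_{\ep--})=0,\qquad \mathrm{ev}(z_{\ep+-})=z_\ep,\qquad \mathrm{ev}(z_{\ep-+})=-\frac{\{l;n-1\}}{\{l;n\}}z_\ep,\\
z_\ep\otimes c=q\frac{\{l;n+1\}}{\{l;n\}}z_{\ep+-}-qz_{\ep-+},
\end{gathered}
\end{equation}
where $\mathrm{ev}$ acts on the last two factors. For $p$, this is a direct computation in $\mathbb V^{\otimes2}$. For $f$, put $u=f_\ep$ and $v_{+-}=v_+\otimes v_-$, and so on. Since $\Delta(E')=E'\otimes K\inv+1\otimes E'$, we have $f_{\ep--}=u\otimes v_{--}$ and
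\begin{align*}
f_{\ep+-}&=u\otimes v_{+-}+\kappa_nE'u\otimes v_{--},\\
f_{\ep-+}&=u\otimes(v_{-+}+\kappa_{n-1}v_{+-})+q\kappa_{n-1}E'u\otimes v_{--},\\
f_{\ep++}&=u\otimes v_{++}+E'u\otimes\bigl(\kappa_nv_{-+}+\kappa_{n+1}(q\inv+\kappa_n)v_{+-}\bigr)+q\kappa_n\kappa_{n+1}E'^2u\otimes v_{--}.
\end{align*}
Now \eqref{TL} follows from
$$
q\inv+\kappa_n=\frac{\{l;n+2\}}{\{l;n+1\}}=\frac{q\kappa_n}{\kappa_{n+1}},\qquad q-\kappa_{n-1}=\frac{\{l;n-1\}}{\{l;n\}}.
$$
The operations of appending a sign commute with module homomorphisms on the preceding factors. So \eqref{TL} remains true after appending further signs, and $\psi$ commutes with all insertions and contractions. Since nonzero quantum integers are units of $A$, every finite module is a direct summand of a sum of tensor powers of $\mathbb V$. Hence $\psi$ extends uniquely to a natural automorphism. It suffices to prove (2) and (3) for tensor powers.

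Induction on the length of $\eta$ gives
$$
f_{\ep\eta}=f_\ep\otimes\sigma^n(f_\eta)+\sum_{k>0}E'^kf_\ep\otimes w_k,
$$
where the $w_k$ depend only on $n$ and $\eta$. Also $p_{\ep\eta}=p_\ep\otimes\sigma^n(p_\eta)$. This proves (2). Finally, $\ol{\kappa_n}=0$, so (3) holds with $gv_+=\frac12(v_++v_-)$ and $gv_-=v_--v_+$.
\end{proof}

\subsection{A twisted product}
We return to general $\g$. For $j\in I_\otimes$, the rank one subalgebra at $j$ has an anti-automorphism $\varrho$ which fixes $K_j$ and exchanges $F_j$ with $E'_j=q_j\inv E_jK_j\inv$. It preserves the coproduct and fixes $B_j$. Through $\varrho$, we regard right modules as left modules.

In this way each $\bN_d$ is a finite module, and the multiplication of $\bN$ is a module homomorphism. The space $\bN_\beta$ has weight $\beta(h_j)$, and $E'_j$ maps it to $\bN_{\beta+\alpha_j}$. The actions for different $j\in I_\otimes$ commute. So the automorphisms of Lemma \ref{IRF} for different $j$ commute, and we write $\psi$ for their product. By naturality, $\psi$ preserves the weights for
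$$
\fra=\{H\in\h\mid\alpha_j(H)=0\text{ for all }j\in I_\otimes\}\supset\h^\theta.
$$

For $y\in\cP\otimes\bN_\beta$ and $y'\in\cP\otimes\bN$, define $y*y'$ by
$$
\psi(y*y')=\psi(y)\,\sigma^\beta(\psi(y')).
$$
The product on the right is that of $\cP\otimes\bN$, in which $\cP$ is central. Iterated products are bracketed from the left.

\begin{prop}\label{twist}
The products $F_{\beta_1}*\cdots*F_{\beta_m}$, with $\beta_1\leq\cdots\leq\beta_m$ in $\Psi$, form a $\cP$-basis of $\cP\otimes\bN$.
\end{prop}

\begin{proof}
We use Harder--Narasimhan polygons of PBW monomials, in the spirit of \cite{BKT14}. For a real number $s$, put $\phi_s(\beta)=\beta(\xi)-s\deg\beta$. For an ordered monomial $\mathbf F=F_{\beta_1}\cdots F_{\beta_m}$, put $\mu_k=\beta_1+\cdots+\beta_k$ and
$$
H_s(\mathbf F)=\sum_k\max(\phi_s(\beta_k),0)=\max_{0\leq k\leq m}\phi_s(\mu_k).
$$
The two expressions agree because the slopes decrease. If $s$ is the slope of $\beta_k$, the maximum is attained at $k$.

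We first show that
\begin{equation}\label{HN}
\text{every monomial $\mathbf F'$ occurring in an element of $\bN_\mu\bN$ satisfies }H_s(\mathbf F')\geq\phi_s(\mu).
\end{equation}
Write $\bN=\bN^{>}\otimes\bN^{\leq}$, where the two subalgebras correspond to the slopes $>s$ and $\leq s$. The function $\phi_s$ is nonnegative on the indices $\nu$ with $\bN^>_\nu\neq0$, and nonpositive on those with $\bN^\leq_\nu\neq0$. Hence
$$
\bN_\mu\bN\subset\sum_{\phi_s(\nu)\geq\phi_s(\mu)}\bN^>_\nu\,\bN\subset\sum_{\phi_s(\nu)\geq\phi_s(\mu)}\bN^>_\nu\,\bN^\leq .
$$
The monomials in $\bN^>_\nu\bN^\leq$ have $H_s=\phi_s(\nu)$, which proves \eqref{HN}.

By Lemma \ref{IRF} (2) and induction on $m$, the difference $F_{\beta_1}*\cdots*F_{\beta_m}-\mathbf F$ is a $\cP$-linear combination of products $y_1\cdots y_m$ of weight vectors such that
$$
y_1\cdots y_k\in\bN_{\mu'_k},\qquad \mu'_k\in\mu_k+\sum_{j\in I_\otimes}\Z_{\geq0}\alpha_j,\qquad\mu'_m=\mu_m,
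$$
and $\mu'_k\neq\mu_k$ for some $k$. We have $\phi_s(\alpha_j)=\alpha_j(\xi)>0$. By \eqref{HN}, every monomial $\mathbf F'$ occurring in such a product satisfies $H_s(\mathbf F')\geq H_s(\mathbf F)$ for all $s$. The inequality is strict if $\mu'_k\neq\mu_k$ and $s$ is the slope of $\beta_k$. So the transition matrix in each weight space is unitriangular with respect to a partial order.
\end{proof}

\subsection{Weight space decomposition of $\cU$}
Put $\cU^d=\cP\,\U^{\imath,d}$. By Proposition \ref{gr}, there is a surjection
\begin{equation}\label{symbol}
\cP\otimes\U_\bullet^-\U^\theta\U_\bullet^+\otimes\bN_d\longrightarrow\cU^d/\cU^{d-1}.
\end{equation}
For $y\in\cP\otimes\bN_d$, let $\la y\ra$ be the image of $\psi(y)$.

\begin{prop}\label{weights}
The $\cU^d$ form an exhaustive algebra filtration of $\cU$, and each $\cU^d$ is a direct sum of weight spaces. For $y\in\cP\otimes\bN_\beta$, the class $\la y\ra$ has weight $-\beta$, and $\la y\ra\la y'\ra=\la y*y'\ra$.
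\end{prop}

\begin{proof}
Let $R_j$ be right multiplication by $B_j$, for $j\in I_\otimes$. These are commuting $\cP$-linear operators on $\cU^d$. By \eqref{rightB}, the map \eqref{symbol} intertwines $R_j$ with the operator $B_j^{l_j}$ on $\cP\otimes\bN_d$. Thus $R_j\la y\ra=[l_j;\beta(h_j)]\la y\ra$.

The algebra $\Ui$ is graded by $\h^\theta$-weights and by the parities of the $h_j$-weights, because its generators are homogeneous. Fix a homogeneous component of $\U^{\imath,d}$ and consider its $\cP$-span. On this span, $R_j$ is annihilated by a product of factors $R_j-[l_j;n]$ in which all $n$ have the same parity. For distinct $n,m$ of the same parity,
$$
[l_j;n]-[l_j;m]=\bigl[\tfrac{n-m}2\bigr]\bigl\{l_j;\tfrac{n+m}2\bigr\}
$$
is a unit of $\cP$. Hence the span is the direct sum of the joint generalized eigenspaces of the $R_j$.

Suppose that $(R_j-[l_j;n])^ku=0$. On a classical weight module, consider the block of $u$ from the eigenspace $l_j=a$ to the eigenspace $l_j=b$. It is killed by $([a;0]-[b;n])^k$. Since $\ol a=\ol b=1$, this scalar vanishes only if $a=q_j^nb$. Therefore $ul_j=q_j^nl_ju$.

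So $\cU^d$ is spanned by weight vectors, and $\la y\ra$ has weight $-\beta$. In particular $\cU^d\cP=\cU^d$, which gives the assertion on the filtration. The product formula follows from $ur=\sigma^\beta(r)u$ for $u\in\cU_{-\beta}$ and $r\in\cP$.
\end{proof}

\subsection{Construction of $\cX,\cY,\cW$}\label{XYW}
By Lemma \ref{IRF} (3), the reductions $y_\beta$ of $\psi(F_\beta)$, $\beta\in\Psi$, form a basis of $\bigoplus_{\beta\in\Psi}\g_{-\beta}$. Put
$$
z_\beta=y_\beta+\theta(y_\beta)\in\frk.
$$
Since $\theta$ reverses degrees, the $z_\beta$, the root vectors of $\g_\bullet$, and a basis of $\frt'$ together form a basis of $\frk$.

\begin{lem}
For $\beta\in\Psi$, there is $Z_\beta\in\cU^{\deg\beta}$ of weight $-\beta$, with class $\la F_\beta\ra$ and reduction $z_\beta$.
\end{lem}

\begin{proof}
Take a representative $Z$ of $\la F_\beta\ra$ of weight $-\beta$. The leading term of $\ol Z$ is $y_\beta$. So $y_\beta$ and $z_\beta$ have $\frt'$-weight $-\beta$, and $\ol Z-z_\beta$ has degree less than $\deg\beta$. By Proposition \ref{gr}, this difference lifts to $\U^{\imath,\deg\beta-1}$. Subtract from $Z$ the component of weight $-\beta$ of such a lift.
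\end{proof}

Let $g$ be the product over $j\in I_\otimes$ of the elements in Lemma \ref{IRF} (3). Then $\Ad g$ fixes $\fra$ and sends $h_j$ to $b_j$. By (M2), the centralizer of $\h'$ in $\g$ is $\g'=\h+\bigoplus_{\gamma\in\Gamma}\frsl_2^\gamma$, with commuting factors $\frsl_2^\gamma$. So the centralizer of $\frt'$ is $\Ad g(\g')$.

For $\gamma\in\Gamma$ we have $\theta\gamma=-\gamma$. Comparing $\fra$-weights, we find $y_\gamma\in\Ad g(\g_{-\gamma})$ and $\theta(y_\gamma)\in\Ad g(\g_\gamma)$. Thus $z_\gamma$ is a nonzero semisimple element of $\Ad g(\frsl_2^\gamma)$. We rescale $F_\gamma$ and $Z_\gamma$ by a complex number so that the adjoint eigenvalues of $z_\gamma$ on this factor are $0,\pm2$.

The centralizer of $\frt'$ in $\frk$ is
$$
\frt=\frt'\oplus\bigoplus_{\gamma\in\Gamma}\C z_\gamma.
$$
It is abelian, so it is a Cartan subalgebra. The element $\xi\in\frt'$ is regular in $\frk$, and the signs of its eigenvalues define a triangular decomposition $\frk=\frn^-\oplus\frt\oplus\frn$.

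Choose PBW root vectors $E_\beta$, $\beta\in\Phi_\bullet^+$, for $\U_\bullet^+$. Set
\begin{align*}
\cY&=\{F_\beta\mid\beta\in\Phi_\bullet^+\}\sqcup\{Z_\beta\mid\beta\in\Psi,\ \beta(\xi)>0\},\\
\cX&=\{Z_\beta\mid\beta\in\Psi,\ \beta(\xi)<0\}\sqcup\{E_\beta\mid\beta\in\Phi_\bullet^+\},\\
\cW&=\{(k_i;0)\mid i\in I\}\cup\{B_j\mid j\in I_\otimes\}\cup\{Z_\gamma\mid\gamma\in\Gamma\}.
\end{align*}
The reductions of $\cY$ and $\cX$ are bases of $\frn^-$ and $\frn$, and those of $\cW$ span $\frt$. We order $\cY$ and $\cX$ as displayed, using the PBW order within each part. We write $Y^a$, $X^b$ and $Z^n$ for ordered monomials in $\cY$, $\cX$ and $\{Z_\gamma\mid\gamma\in\Gamma\}$.

\begin{theo}\label{PBW}
Every element of $\cU$ is uniquely a finite sum
$$
\sum Y^a\,r_{a,n,b}\,Z^nX^b,\qquad r_{a,n,b}\in\cR.
$$
It lies in $\cU^d$ if and only if only monomials of degree at most $d$ occur. The map $\cU\to\hU$ is injective, and $\ol{\cU}=U(\frk)$.
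\end{theo}

\begin{proof}
For $i\in I_\bullet$ we have $E_iy=yE_i-K_i(y\rad E_i)$, so $\U^\theta\U_\bullet^+\bN_d=\U^\theta\bN_d\U_\bullet^+$. By \eqref{symbol} and Propositions \ref{twist} and \ref{weights}, the monomials $Y^aZ^nX^b$ of degree $d$ span $\cU^d/\cU^{d-1}$ as a left $\cR$-module. Induction on $d$ gives the spanning assertions, since $\cR$ can be moved past weight vectors.

Suppose that a sum with coefficients not all zero maps to zero in $\hU$. Divide the coefficients by the largest possible power of $q-1$ and reduce. The result contradicts the PBW theorem for $\frk$. The remaining assertions follow.
\end{proof}

\section{Highest weights}
\subsection{Rigidity}\label{rigidity}
Define a linear map $\frt'\to\hU$, $t\mapsto\hat t$, by
$$
b_j\mapsto(d_j\hbar)\inv\log l_j,\qquad \ol{(k_i;0)}\mapsto(d_i\hbar)\inv\log k_i.
$$
The elements $\hat t$ commute, $\hat t$ reduces to $t$, and $[\hat t,u]=\mu(t)u$ for $u\in\cU_\mu$. By Lemma \ref{IRF} (1) with $l=1$, they act diagonalizably with complex eigenvalues on completed finite $\U$-modules. Below, $U(\frk)_\mu$ denotes a weight space for $\frt'$.

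\begin{prop}\label{rigid}
There is an isomorphism $\hU\simeq U(\frk)\hh$, equal to the identity modulo $\hbar$, with the following properties.
\begin{enumerate}
\item It sends $\hat t$ to $t$, and it identifies $U(\frk)_\mu\hh$ with the completion of $\cU_\mu$.
\item Every $\hU$-direct summand $L$ of a completed finite $\U$-module is isomorphic to $\ol L\hh$ as a $\frk$-module.
\end{enumerate}
\end{prop}

\begin{proof}
The second Hochschild cohomology of $U(\frk)$ is $H^2(\frk,U(\frk))$. The adjoint module $U(\frk)$ is a sum of finite-dimensional simple modules, and the nontrivial ones have no cohomology. Moreover $H^2(\frk,\C)=0$, because the center of $\frk$ has dimension at most one. Hence the deformation $\hU$ is trivial, and we may identify it with $U(\frk)\hh$.

Suppose that $\hat t\in U(\frk)_0\hh+\hbar^nu(t)$ modulo $\hbar^{n+1}$, where $n\geq1$ and $u(t)\in\bigoplus_{\mu\neq0}U(\frk)_\mu$. Commutativity gives $[t_1,u(t_2)]=[t_2,u(t_1)]$. So $u(t)=[t,v]$ for some $v$, and conjugation by $1+\hbar^nv$ removes this term. In the limit, all $\hat t$ lie in $U(\frk)_0\hh$.

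Now $\operatorname{ad}\hat t$ preserves $U(\frk)_\nu\hh$ and is congruent to $\nu(t)$ there. It follows that $\cU_\mu\subset U(\frk)_\mu\hh$. By Theorem \ref{PBW}, the latter space is the completion of the former. The difference $c(t)=\hat t-t$ commutes with $\cU$, so it is central.

If $\frk$ has a nonzero center, use (M3) to choose $t_0\in\frt'$ of the form $z+t_1$, where $z\neq0$ is central and $t_1\in\frt\cap[\frk,\frk]$. There is an automorphism of $U(\frk)\hh$ which fixes $[\frk,\frk]$ and sends $z$ to $z+c(t_0)$. After composing with its inverse, we have $\hat t_0=t_0$, and all $c(t)$ are still central.

Let $L$ be as in (2). It is a trivial deformation as a $[\frk,\frk]$-module, by Whitehead's lemma. The element $z=\hat t_0-t_1$, if present, is a difference of commuting operators that are diagonalizable with complex eigenvalues. So it has the same property, and (2) follows. For the same reason, $c(t)=\hat t-t$ is diagonalizable on $L$ with complex eigenvalues. It is divisible by $\hbar$, so it acts by zero. By faithfulness, $c(t)=0$.
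\end{proof}

We fix such an identification from now on.

\subsection{Verma modules}\label{Verma}
Put $\cI=\sum_{x\in\cX}\cU x$. Let $\pi:\cU\to S(\frt)\hh$ be induced by the projection of $U(\frk)$ onto $S(\frt)$ along $\frn^-U(\frk)+U(\frk)\frn$. It vanishes on $\cU_\mu$ for $\mu\neq0$. It is an algebra homomorphism on $\cU_0$, because $\xi$ is regular. Set
$$
C=\pi(\cU_0),\qquad w_\gamma=\pi(Z_\gamma).
$$

\begin{theo}\label{conj}
The left ideal $\cI$ is spanned by the terms with $b\neq0$ in Theorem \ref{PBW}. We have
$$
\cU_0/(\cI\cap\cU_0)\simeq C=\cR[w_\gamma\mid\gamma\in\Gamma],
$$
which is a polynomial ring over $\cR$ with completion $S(\frt)\hh$. Moreover, the following hold.
\begin{enumerate}
\item $\cU$ is the product of the three $A$-subalgebras generated by $\cY$, by $\cW\cup\cR$, and by $\cX$.
\item The elements of $\cX,\cY,\cW$ are weight vectors with reductions in $\frk$. Those of $\cW$ commute with $\cR$.
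\item $[w,w']\in(q-1)\cI$ for all $w,w'\in\cW$.
\item The reductions of $\cY,\cW,\cX$ span $\frn^-$, $\frt\supset\frt'$, and $\frn$, respectively.
\end{enumerate}
Thus \cite[Conjecture 3.3.3]{Wa21} holds for every regular marking.
\end{theo}

\begin{proof}
If $\mu(\xi)>0$, then $U(\frk)_\mu\subset U(\frk)\frn$. Hence the map $\cU\to(U(\frk)/U(\frk)\frn)\hh$ kills $\cI$. It is injective on $\bigoplus Y^a\cR Z^n$, by the reduction argument in the proof of Theorem \ref{PBW}. The terms with $b\neq0$ lie in $\cI$, so they span it. Taking weight zero gives the description of $C$, and $\ol C=S(\frt)$.

Since $C$ is commutative, $[w,w']\in\cI$. Since $\frt$ is abelian, $[w,w']\in(q-1)\cU$. As $\cI$ is a direct summand of the $A$-module $\cU$, we obtain (3). The other items were proved in Section \ref{XYW}. For $A=\K_1$, items (1)--(4) give the four parts of the conjecture.
\end{proof}

The left ideal $\cI$ contains all $\cU_\mu$ with $\mu(\xi)>0$. So $\cU/\cI$ is a $(\cU,C)$-bimodule, and it is free over $C$ on the monomials $Y^a$.

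\begin{cor}\label{allVerma}
Let $\F'$ be an extension field of $\F$, and $\chi:C\to\F'$ an $A$-algebra homomorphism. The Verma module $(\cU/\cI)\otimes_C\F'_\chi$ has the basis $\{Y^a\otimes1\}$ and a unique irreducible quotient. Different $\chi$ give nonisomorphic quotients.
\end{cor}

\begin{proof}
If $Y^a$ has weight $\mu$, then $\cR$ acts on $Y^a\otimes1$ by $\chi\circ\sigma^\mu$. These characters are distinct for distinct $\mu|_{\frt'}$, so submodules are graded. The top weight space is a line which generates the module, and $C$ acts on it by $\chi$. Both assertions follow.
\end{proof}

\subsection{Coordinates on the space of highest weights}
In the rest of the paper, $A=\C\hh$. We view elements of $C_\F$ as functions of $\lm\in\frt^*$. For example, $l_j$ is the function $q_j^{\lm(b_j)}$, and $B_j$ is $[\lm(b_j)]_{q_j}$. Let $C^d=\pi(\cU^d)_\F$. It is spanned over $\cR_\F$ by the monomials $w^n$ with $\sum n_\gamma\deg\gamma\leq d$.

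Let $\Lambda\subset\frt^*$ be the set of highest weights of the irreducible $\frk$-modules occurring in finite-dimensional $\g$-modules. It is Zariski dense. For $\lm\in\Lambda$, let $L_\lm$ be the trivial deformation of the corresponding module. By Proposition \ref{rigid}, it is a direct summand of a finite $\U$-module.

Let $V$ be a finite $\U$-module with $V_\F$ irreducible, and let $V_\tp$ be the sum of its weight spaces on which $\xi$ is maximal. Then $\ol{V_\tp}$ is an irreducible $\g'$-module, so it has a single $\h'$-weight $\nu$. The \emph{top} of $L_\lm\otimes V$ is its weight space of $\frt'$-weight $\lm+\nu$.

\begin{lem}\label{matrix}
There is an algebra homomorphism $N:\cU_0\to\End(V_\tp)\otimes C_\F$ such that, for each $\lm\in\Lambda$, the matrices $N(u)(\lm)$ give the action of $\cU_0$ on the top of $L_\lm\otimes V$ in some basis. It has the following properties.
\begin{enumerate}
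\item $N(r)=\sigma^\nu(r)$ for $r\in\cR$.
\item The entries of $N(Z_\gamma)-w_\gamma K_\gamma\inv$ lie in $C^{\deg\gamma-1}$.
\item In a weight basis of $V_\tp$, the entries of $N(Z_\gamma)$ lie in $S(\frt)\hh$, and the diagonal entries reduce to $z_\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
We compute in the dual right module $L_\lm^*\otimes V^*$. Let $m$ generate the top weight space of $L_\lm^*$. On $m\otimes V^*$, the element $B_j$ acts as $B_j^{l_j}$ evaluated at $\lm$. So the dual of the top consists of the vectors $m\otimes\psi(v)(\lm)$ with $v\in V_\tp^*$.

Write $u\in\cU_0$ as $\sum r_ia_i$ with $r_i\in\cP$ and $a_i\in\Ui$. The vector $(m\otimes\psi(v)(\lm))u$ lies in $m\otimes V^*$. Projecting onto this subspace, we see that it equals $m$ tensored with the value at $\lm$ of
\begin{equation}\label{act}
\sum_i\sigma^\nu(r_i)\,\pi(a_{i(1)})\;\psi(v)a_{i(2)}\ \in C_\F\otimes V^*.
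\end{equation}
Applying $\psi\inv$ defines $N(u)$. By the density of $\Lambda$, the map $N$ is well defined and multiplicative. Property (1) is clear.

For $\lm\in\Lambda$, the matrix $N(Z_\gamma)(\lm)$ has entries in $A$. It reduces to the sum of the scalar $\lm(z_\gamma)$ and the matrix of $z_\gamma$ on the reduction of $\psi(V^*_\tp)$. The latter matrix has zero diagonal, because $z_\gamma$ changes $\fra$-weights by $\pm\gamma$. Density gives (3).

It remains to prove (2). For $y\in\bG_d$, let $\delta(y)=y_{(0)}\otimes y_{(1)}$ be the component of $\Delta(y)$ of bidegree $(d,0)$. If $a\in\U^{\imath,d}$ has leading term $y$, then $\Delta(a)\in\U^{\imath,d}\otimes\U_\F$, and its class in $\bG_d\otimes\U_\F$ is $\delta(y)$. Indeed, this holds for the generators of $\Ui$, and their leading terms generate $\bG$. For $u\in\U_J$, we have
$$
\delta(y\rad u)=(y_{(0)}\rad u_{(2)})\otimes S(u_{(1)})y_{(1)}u_{(3)}.
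$$
Together with Lemma \ref{nil}, this shows that $\delta(\bN)\subset\bN\otimes\U$. It also shows that
$$
\mathsf c:V^*\otimes\bN\to\bN\otimes V^*,\qquad v\otimes y\mapsto y_{(0)}\otimes vy_{(1)}
$$
is a homomorphism of right $\U_J$-modules. Hence $\mathsf c$ commutes with $\psi$.

Let $v\in V^*_\tp$. For $j\in J$ we have $vF_j=0$, since $\alpha_j(\xi)>0$. In particular, the $E'_j$ kill $v$ in the left module structure. Moreover,
$$
\delta(F_\gamma)\in F_\gamma\otimes K_\gamma\inv+\sum_{j\in J}\bN\otimes F_j\U .
$$
Lemma \ref{IRF} (2) therefore gives
\begin{equation}\label{braid}
\mathsf c\bigl(\psi(v)\otimes\sigma^\nu\psi(F_\gamma)\bigr)=\mathsf c\,\psi(v\otimes F_\gamma)=\psi(F_\gamma\otimes vK_\gamma\inv).
\end{equation}
By the same lemma, the right side is $\psi(F_\gamma)\otimes\psi(vK_\gamma\inv)$ plus terms with first factor $\psi(y)$, where $y\in\bN_\beta$ and $\beta|_{\h'}\neq0$.

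Put $d=\deg\gamma$. Modulo $C^{d-1}$, the expression \eqref{act} for $u=Z_\gamma$ is obtained from the left side of \eqref{braid} by applying the map $\cP\otimes\bN_d\to C^d/C^{d-1}$ induced by $\pi$. This map sends $\psi(F_\gamma)$ to $w_\gamma$. It kills the other $\psi(y)$, because the classes $\la y\ra$ have nonzero weight. This proves (2).
\end{proof}

\begin{theo}\label{coord}
There are constants $s_\gamma\in\C\hh$ such that $C$ is the polynomial ring over $\cR$ in the functions
$$
\lm\longmapsto[\lm(z_\gamma)+s_\gamma]_{q_\gamma}\qquad(\gamma\in\Gamma).
$$
\end{theo}

\begin{proof}
Write $t_\gamma=\lm(z_\gamma)$. Together with $\lm|_{\frt'}$, these are coordinates on $\frt^*$. Let $D_\gamma$ be the shift $t_\gamma\mapsto t_\gamma+2$, and $D'_\nu$ the shift of $\lm|_{\frt'}$ by $\nu$. Put $\mathsf E_\gamma=D_\gamma+1+D_\gamma\inv$.

\emph{Step 1: difference operators on $C_\F$.}
Let $\Omega$ be the set of integral weights $\nu$ of $\g$ which are orthogonal to $\Gamma$ and satisfy $(\nu,\beta)>0$ and $(\nu+\gamma,\beta)>0$ for all $\gamma\in\Gamma$ and all roots $\beta$ with $\beta(\xi)>0$. The restrictions of these weights span $(\h')^*$. For $\nu\in\Omega$, apply Lemma \ref{matrix} to the modules with extremal weights $\nu$ and $\nu+\gamma$. In the first case $V_\tp$ has the single weight $\nu$. In the second it has the weights $\nu,\nu\pm\gamma$.

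By Proposition \ref{rigid} (2), $L_\lm\otimes V$ is a trivial deformation. Its top is killed by $\frn$, and the $\frt$-weights there are obtained by adding to $\lm$ those of $g\ol{V_\tp}$. Hence $\tr N(u)$ equals $D'_\nu\pi(u)$ in the first case, and $D'_\nu\mathsf E_\gamma\pi(u)$ in the second.

The lemma now shows that $D'_\nu$ preserves $C_\F$ and sends $rw^n$ to $\sigma^\nu(r)w^n$ plus terms of lower degree. In particular, it is bijective on each $C^d$. It follows that $\mathsf E_\gamma$ is an $\cR_\F$-linear operator on $C_\F$, and that
$$
\mathsf E_\gamma w^n=(q_\gamma^{2n_\gamma}+1+q_\gamma^{-2n_\gamma})\,w^n+(\text{terms of lower degree}).
$$
The $\mathsf E_\gamma$ commute, and these eigenvalues separate the indices $n$. So they are simultaneously diagonalizable on $C_\F$. Each joint eigenspace is generated over $\cR_\F$ by a unique element with leading term $w^n$. Let $u_\gamma$ be the one with leading term $w_\gamma$.

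\emph{Step 2: solving the difference equations.}
We use that a shift-invariant element of $S(\frt)\hh_\F$ is constant in the direction of the shift. By uniqueness, $D'_\nu u_\gamma=u_\gamma$ for $\nu\in\Omega$. So $u_\gamma$ does not depend on $\lm|_{\frt'}$.

For $\gamma'\neq\gamma$ we have $(D_{\gamma'}-1)^2u_\gamma=0$, so $u_\gamma$ has degree at most one in $t_{\gamma'}$. Then $u_\gamma^2$ is killed by $(\mathsf E_{\gamma'}-3)^2$. By diagonalizability it is killed by $\mathsf E_{\gamma'}-3$. This forces the degree in $t_{\gamma'}$ to be zero.

Finally, $(D_\gamma-q_\gamma^2)(D_\gamma-q_\gamma^{-2})u_\gamma=0$. Writing $t=t_\gamma$ and $q_\gamma=e^\eta$, we conclude that
$$
u_\gamma=a\cosh(\eta t)+b\sinh(\eta t),\qquad a,b\in\F.
$$
The space $C^{\deg\gamma-1}$ lies in the algebra generated by $\cR_\F$ and the $u_{\gamma'}$ with $\gamma'\neq\gamma$. So its elements do not depend on $t$, and $\partial_tw_\gamma=\partial_tu_\gamma$. Since $w_\gamma\equiv t$ modulo $\hbar$, we obtain
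$$
b'=b\eta\in1+\hbar A,\qquad a'=a\eta^2\in\hbar A,\qquad \partial_tw_\gamma\equiv b'+a't\pmod{\hbar^2}.
$$

\emph{Step 3: $a\in A$.}
Let $N=N(Z_\gamma)$ be the $3\times3$ matrix from Step 1, and put $Q=\tr N^2-\frac13(\tr N)^2$. The eigenvalues of $N$ are $D'_\nu D_\gamma^ew_\gamma$ for $e=0,\pm1$, and $Q$ is one third of the sum of the squares of their differences. Hence
$$
Q\equiv8(b'+a't)^2,\qquad\partial_tQ\equiv16a'b'\pmod{\hbar^2}.
$$
On the other hand, $\partial_tN=(\partial_tw_\gamma)K_\gamma\inv$ by Lemma \ref{matrix} (2). Here $K_\gamma\inv\equiv1-\eta H$ modulo $\hbar^2$, with $H=\operatorname{diag}(2,0,-2)$. Therefore
$$
\partial_tQ\equiv-2\eta\,(\partial_tw_\gamma)\tr(HN)\equiv0\pmod{\hbar^2}
$$
by Lemma \ref{matrix} (3). So $a'\in\hbar^2A$, which means $a\in A$.

Define $s_\gamma\in A$ by $\tanh(\eta s_\gamma)=a/b$. Then $u_\gamma$ is a unit multiple of $[t+s_\gamma]_{q_\gamma}$, and it lies in $C_\F\cap S(\frt)\hh=C$. The change of variables from the $w_\gamma$ to the $u_\gamma$ is unitriangular, so the theorem follows.
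\end{proof}

\section{Category $\cO$}
\subsection{The equivalence}
Put $\frt^*_A=\frt^*\otimes A$. Since $S(\frt)\hh$ is the completion of $C$, the $A$-algebra homomorphisms $C\to A$ are exactly the evaluations at points $\lm\in\frt_A^*$. Theorem \ref{coord} describes this correspondence. Let $M^\imath(\lm)$ and $L^\imath(\lm)$ be the Verma module over $\F$ and its irreducible quotient from Corollary \ref{allVerma}. They are classical weight modules. On such modules, $\Ui_\F$ and $\cU_\F$ have the same submodules and homomorphisms.

Suppose that a classical weight module is generated by a vector which is killed by $\cX$ and is an eigenvector of $\cW$ with eigenvalues in $A$. Then it is a quotient of some $M^\imath(\lm)$. In particular, after extension of scalars, the modules $L^\imath(\lm)$ include all irreducible classical highest weight modules in the sense of \cite{Wa21}.

Let $M(\lm)$ and $L(\lm)$ be the Verma module and the irreducible highest weight module over $\frk_\F$.

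\begin{defi}
Let $\cO^\imath$ be the category of classical weight modules having a finite filtration by quotients of modules $M^\imath(\lm)$, $\lm\in\frt_A^*$. Let $\cO(\frk)$ be the category of $\frk_\F$-modules on which $\frt'$ is diagonalizable and which have a finite filtration by quotients of modules $M(\lm)$, $\lm\in\frt_A^*$.
\end{defi}

The BGG category of $\frk_\F$ with weights in $\frt_A^*$ is a full subcategory of $\cO(\frk)$ with the same irreducible objects. The two coincide when $\Gamma=\emptyset$. In a classical weight module, we say that a vector has weight $\mu\in(\frt')^*\otimes A$ if $\cR$ acts on it by evaluation at $\mu$.

\begin{theo}\label{equiv}
There is an equivalence of abelian categories $\cO^\imath\simeq\cO(\frk)$. It preserves the underlying vector spaces and their $\frt'$-weight decompositions. It sends $M^\imath(\lm)$ to $M(\lm)$ and $L^\imath(\lm)$ to $L(\lm)$.
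\end{theo}

\begin{proof}
Let $\mathcal A$ be either $\cU$ or $U(\frk)\otimes A$. By Proposition \ref{rigid}, both are graded subalgebras of
$$
\mathcal D=\bigoplus_\eta U(\frk)_\eta\hh,
$$
and in both cases $\mathcal D_\eta$ is the completion of $\mathcal A_\eta$. Call an $\mathcal A_\F$-module $M$ \emph{admissible} if it is a direct sum of finite-dimensional weight spaces $M_\mu$, $\mu\in(\frt')^*\otimes A$, and there are $A$-lattices $M^\circ_\mu\subset M_\mu$ whose sum is stable under $\mathcal A$.

For an admissible module, each map $\mathcal A_\eta\to\operatorname{Hom}_A(M^\circ_\mu,M^\circ_{\mu+\eta})$ extends by continuity to $\mathcal D_\eta$. This makes $M$ a $\mathcal D$-module, independently of the choice of lattices. Restricting to the other subalgebra gives an admissible module over it, and the two constructions are mutually inverse. Linear maps between finite-dimensional $\F$-spaces are continuous, and subspaces are closed. So the two module structures have the same homomorphisms and the same submodules.

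We show that every $M\in\cO^\imath$ is admissible. By Theorem \ref{conj}, the $A$-span of the vectors $Y^a\otimes1$ in $M^\imath(\lm)$ is stable under $\cU$. Hence all quotients of $M^\imath(\lm)$ are admissible.

For general $M$, choose finitely many weight vectors generating $M$. Let $M'$ be the sum of the spaces $M_{\mu+\eta}$, where $\mu$ is the weight of a generator and $\eta$ is a sum of weights of elements of $\cX$, possibly empty. The weights of $\cX$ are positive on $\xi$ and those of $\cY$ are negative. So $M'$ is finite-dimensional. It is stable under $\cX$, $\cW$ and $\cR$.

The given filtration of $M$ induces one on $M'$, whose quotients have graded lattices stable under these operators. Lift bases of these lattices to weight vectors in $M'$. The finitely many elements of $\cX\cup\cW$ then act by block triangular matrices with integral diagonal blocks. After rescaling the blocks of the basis by powers of $\hbar$, all entries are integral. The ring $\cR$ acts on the basis vectors by scalars in $A$. So we obtain a graded lattice $M'^\circ\subset M'$ stable under $\cX$, $\cW$ and $\cR$. By Theorem \ref{PBW},
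$$
\cU M'^\circ=\sum_aY^aM'^\circ .
$$
This submodule spans $M$ and has finitely generated weight spaces. Thus $M$ is admissible. The same argument, with the PBW theorem for $\frk$, applies to $\cO(\frk)$.

Let $v$ be a weight vector in an admissible module. By continuity, the conditions $\cX v=0$ and $\frn v=0$ are both equivalent to $\mathcal D_\eta v=0$ for all $\eta$ with $\eta(\xi)>0$. If they hold, then $C$ acts on $v$ by evaluation at $\lm$ if and only if $\frt$ acts on $v$ by $\lm$. Hence highest weight modules of highest weight $\lm$ correspond to each other, and so do $\cO^\imath$ and $\cO(\frk)$. The Verma modules correspond because their weight spaces have equal dimensions. Therefore their irreducible quotients correspond too.
\end{proof}

\subsection{Character formula}
Let $\Phi_\frk^+$ be the set of roots of $\frn$, with half sum $\rho$, and put $w\cdot\lm=w(\lm+\rho)-\rho$. The character of $M^\imath(\lm)$ is the restriction to $\frt'$ of $e^\lm\prod_{\alpha\in\Phi_\frk^+}(1-e^{-\alpha})\inv$.

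For $\lm\in\frt_A^*$, let $W_\lm$ be the Coxeter group generated by the reflections in the roots $\alpha$ of $\frk$ with $\lm(\alpha^\vee)\in\Z$. Write $\ell$, $\leq$ and $P_{y,w}$ for its length function, Bruhat order and Kazhdan--Lusztig polynomials. We call $\lm$ antidominant if $(\lm+\rho)(\alpha^\vee)\notin\Z_{>0}$ for all $\alpha\in\Phi^+_\frk$. Every element of $\frt^*_A$ has the form $w\cdot\lm$ with $\lm$ antidominant and $w\in W_\lm$.

\begin{cor}\label{KL}
Every object of $\cO^\imath$ has finite length. Let $\lm\in\frt_A^*$ be antidominant, and let $w\in W_\lm$ have minimal length among the elements with the same value $w\cdot\lm$. Then, in the Grothendieck group of $\cO^\imath$,
$$
[L^\imath(w\cdot\lm)]=\sum_{y\leq w}(-1)^{\ell(w)-\ell(y)}P_{y,w}(1)\,[M^\imath(y\cdot\lm)].
$$
\end{cor}

\begin{proof}
For a complex reductive Lie algebra, this is the Kazhdan--Lusztig formula \cite{BB81,BK81}. For arbitrary weights, see \cite{So90} and \cite[Theorem 1.1]{KT00}. It also holds over $\F$. Indeed, the modules involved are defined over a finitely generated extension of $\mathbb Q$, such a field embeds in $\C$, and irreducible highest weight modules are absolutely irreducible. Now apply Theorem \ref{equiv}.
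\end{proof}

In the same way, the classical theorems on Verma modules \cite[Chapters 1, 4--6]{H08} give the following.

\begin{cor}
Let $\lm,\mu\in\frt_A^*$.
\begin{enumerate}
\item $M^\imath(\lm)$ is irreducible if and only if $\lm$ is antidominant.
\item $\operatorname{Hom}(M^\imath(\mu),M^\imath(\lm))$ has dimension at most one, and its nonzero elements are injective. It is nonzero if and only if $\mu$ is strongly linked to $\lm$.
\item $L^\imath(\lm)$ is finite-dimensional if and only if $\lm(\alpha^\vee)\in\Z_{\geq0}$ for all $\alpha\in\Phi_\frk^+$. In that case, it has a resolution whose $k$-th term is $\bigoplus_{\ell(w)=k}M^\imath(w\cdot\lm)$.
\end{enumerate}
\end{cor}

\section*{List of regular markings}
We use the names and vertex labels of the table in \cite{Wa21}. In type EIII we take $I_\otimes=\emptyset$, as drawn there. We keep the markings of that table, with two changes:
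$$
\text{CI}:\ I_\otimes=\{n,n-2,n-4,\dots\},\qquad\qquad\text{FI}:\ I_\otimes=\{2,4\}.
$$
Condition (M1) can be read off the diagrams.

For (M3), note that every unmarked white vertex $i$ satisfies either $\alpha_i|_{\h^\theta}\neq0$, or $\alpha_i(h_j)=-1$ for some $j\in I_\otimes$. In both cases $b_i$ is a sum of vectors of nonzero $\frt'$-weight. Hence a character of $\frk$ vanishing on $\frt'$ vanishes on all the generators of $\frk$.

For (M2), let $\Phi_{\mathrm{re}}$ be the system of roots vanishing on $\h^\theta$. Then $\pm\Gamma$ is the set of roots in $\Phi_{\mathrm{re}}$ orthogonal to the marked simple roots. We use the standard coordinates $\epsilon_a$.

\begin{itemize}
\item \textbf{AI.} The marked roots $\epsilon_a-\epsilon_{a+1}$ pair off all coordinates but at most one. So $\Gamma=\emptyset$.
\item \textbf{AII, EIV.} $\Phi_{\mathrm{re}}=\emptyset$.
\item \textbf{AIII, AIV, CII, DII, EIII, EVII, FII.} $\Phi_{\mathrm{re}}$ is already a product of copies of $A_1$.
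\item \textbf{BI, BII, DI, DIII.} $\Phi_{\mathrm{re}}$ has type $B_p$ or $D_p$. The marked roots $\epsilon_a-\epsilon_{a+1}$ pair off all $p$ coordinates but at most one, say $\epsilon_u$. So $\Gamma$ is contained in the orthogonal set formed by the corresponding roots $\epsilon_a+\epsilon_{a+1}$ and $\epsilon_u$.
\item \textbf{CI.} $\Gamma$ consists of $\epsilon_{n-2}+\epsilon_{n-1},\ \epsilon_{n-4}+\epsilon_{n-3},\dots$, together with $2\epsilon_1$ if $n$ is even.
\item \textbf{EII, EVI, EIX.} $\Phi_{\mathrm{re}}$ has type $D_4$ and one root is marked. So $\pm\Gamma$ has type $3A_1$.
\item \textbf{EI, EV, EVIII.} The markings are $\{2,3,5\}$, $\{2,3,5,7\}$ and $\{2,3,5,7\}$. Taking orthogonal complements one root at a time gives the types $A_1$, $3A_1$ and $4A_1$. In $E_8$, the other possible outcome is $D_4$. It would force the four marked roots to lie in a subsystem of type $D_4$, which is impossible for pairwise nonadjacent simple roots.
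\item \textbf{FI.} $\Gamma=\{\epsilon_1+\epsilon_2,\ \frac12(\epsilon_1-\epsilon_2+\epsilon_3+\epsilon_4)\}$.
\item \textbf{G.} $\Gamma$ consists of one root.
\end{itemize}

\end{document}
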